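# Diagonal actions, convex cores and the marked length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dey and Liu proved that if the diagonal action of a group on a product of two proper CAT(0) spaces is convex cocompact, and some element has rank one in both spaces, then the two marked length spectra are proportional. We remove the rank one hypothesis: in general the spectra agree after rescaling the factors of an invariant product decomposition. For minimal actions on irreducible spaces we also remove discreteness and cocompactness. We then prove the converse of the Dey–Liu theorem for closed negatively curved manifolds of every dimension. The main step is that every topological conjugacy between contact Anosov flows is $C^1$, with no bunching assumption. In particular, the marked length spectrum of a closed negatively curved manifold determines its volume.

## 1. Introduction

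All actions are by isometries. An action of $\Gamma$ on a CAT(0) space $X$ is *convex cocompact* if it is cocompact on some nonempty invariant closed convex subset. It is *minimal* if $X$ is the only nonempty invariant closed convex subset. Its *marked length spectrum* is $\ell_X(\gamma)=\inf_x d(x,\gamma x)$. The space $X$ is *irreducible* if it is neither a point nor a nontrivial metric product.

Delzant asked whether, given two proper cocompact actions of $\Gamma$ on CAT(0) spaces $X_1,X_2$, the diagonal action on $X_1\times X_2$ is convex cocompact [DL, Question 1.1]. Dey and Liu showed that in general it is not, and asked for exact conditions under which it is.

### Previous results

**Theorem (Dey–Liu [DL, Theorem 1.2]).** *Let $\Gamma$ act properly discontinuously on proper CAT(0) spaces $X_1,X_2$, with some element acting as a rank one isometry on both. If the diagonal action is convex cocompact, then $\ell_{X_1}=\lambda\ell_{X_2}$ for some $\lambda>0$.*

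Without a rank one element, rigidity was known in two related settings. Kleiner–Leeb [KL] and Quint [Qu] treat invariant convex sets in symmetric spaces. Bennett–Mooney–Spatzier [BMS] treat affine maps, that is, maps with convex graph, defined on geodesically complete CAT(0) spaces with a geometric action.

For closed negatively curved manifolds, the converse of the Dey–Liu theorem holds whenever equal marked length spectra force an equivariant isometry. That they always do is the Burns–Katok conjecture [BK]. It is known for surfaces [Ot, Cr], when one metric is locally symmetric [H2, BCG], and for sufficiently close metrics [GL]. It is open in general (see [Hu]).

Equal marked length spectra give a topological conjugacy of the geodesic flows. Such a conjugacy was known to be $C^1$ for surfaces (Feldman–Ornstein [FO]), and when both flows have $C^1$ Anosov splittings (Gogolev–Rodriguez Hertz [GRH1]; see [GRH2] for higher regularity). Hamenstädt [H2] proved equality of volumes when one of the splittings is $C^1$.

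### New results

The first theorem needs no rank one element, discreteness, cocompactness or geodesic completeness.

**Theorem A.** *Let $X_1,X_2$ be irreducible proper CAT(0) spaces with finite-dimensional Tits boundaries. Let a group $\Gamma$ act on each of them minimally and without a fixed point at infinity. Suppose that the diagonal action preserves a closed convex set $C$ with $\emptyset\ne C\ne X_1\times X_2$. Then $\ell_{X_1}=\lambda\ell_{X_2}$ for some $\lambda>0$, and both projections $C\to X_i$ are proper and onto.*

So if the spectra are not proportional, the closed convex hull of every diagonal orbit is the whole product.

The second theorem has the hypotheses of Dey and Liu with the rank one assumption deleted.

**Theorem B.** *Let an infinite group $\Gamma$ act properly discontinuously on proper CAT(0) spaces $X_1,X_2$, with convex cocompact diagonal action. Then there are closed convex sets $Y_i\subset X_i$ on which $\Gamma$ acts minimally and cocompactly, splittings*
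$$Y_i=Y_i^1\times\dots\times Y_i^m\qquad(i=1,2)$$
*into unbounded factors on which $\Gamma$ acts factorwise, and numbers $\lambda_1,\dots,\lambda_m>0$ with the following property. For each $j$, the diagonal action on $Y_1^j\times Y_2^j$ is convex cocompact, and for $y_i\in Y_i^j$,*
$$\sup_{\gamma\in\Gamma}\,\bigl|d(y_1,\gamma y_1)-\lambda_j\,d(y_2,\gamma y_2)\bigr|<\infty .$$
*In particular, $X_1$ and $\lambda_1Y_2^1\times\dots\times\lambda_mY_2^m$ have the same marked length spectrum.*

In a product of two unbounded proper CAT(0) spaces, every line bounds a flat half-plane. Hence a rank one element in just one $X_i$ forces $m=1$, and Theorem B contains the Dey–Liu theorem.

Separate scaling factors cannot be avoided. The identity map $A\times B\to A\times 2B$ has convex graph. For a product group acting geometrically on $A\times B$, this gives a convex cocompact diagonal action with non-proportional spectra.

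The third theorem answers Delzant's question exactly for closed negatively curved manifolds.

**Theorem C.** *Let $\Gamma$ act freely, properly discontinuously and cocompactly on smooth negatively curved Hadamard manifolds $X_1,X_2$ of dimension at least $2$. The following are equivalent.*

1. *The diagonal action is convex cocompact.*
2. *The diagonal action is not minimal.*
3. *$\ell_{X_1}=\lambda\ell_{X_2}$ for some $\lambda>0$.*
4. *After rescaling $X_2$, the geodesic flows are conjugate by a $\Gamma$-equivariant $C^1$ diffeomorphism $SX_1\to SX_2$.*

The implication (3)⇒(4) comes from the next theorem. A *contact Anosov flow* is an Anosov flow on a closed manifold that is the Reeb flow of a smooth contact form.

**Theorem D.** *Let $\varphi_1^t,\varphi_2^t$ be contact Anosov flows on $N_1,N_2$. Every homeomorphism $h:N_1\to N_2$ with $h\circ\varphi_1^t=\varphi_2^t\circ h$ for all $t$ is a $C^1$ diffeomorphism.*

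Dey and Liu conjectured that condition (1) of Theorem C forces an equivariant homothety $X_1\to X_2$ [DL, Conjecture 1.4]. They noted that this would follow from the Burns–Katok conjecture. We prove neither conjecture, but we show that they are equivalent.

**Corollary E.** *(a) Closed negatively curved manifolds with the same marked length spectrum have the same volume.*

*(b) The Dey–Liu conjecture is equivalent to the Burns–Katok conjecture.*

Sections 2–4 prove Theorems A and B. Section 5, which is independent of them, proves Theorem D. Section 6 proves Theorem C and Corollary E.

## 2. Rays in a convex subset of a product

### Background

Let $X$ be a proper CAT(0) space, and let $\angle$ be the angular metric on $\partial X$. Points at angle $\pi$ are *antipodes*.

Let $TX$ be the set of constant-speed rays, with speed $0$ allowed, modulo bounded distance. Give it the metric $\lim_{t\to\infty} d(u(t),v(t))/t$. This is the Euclidean cone over $(\partial X,\angle)$, and it is CAT(0) [BH, II.9.8, II.9.13, II.3.14]. We write $|u|$ for the speed, identify $\partial X$ with $\{|u|=1\}$, and put $\langle u,v\rangle=|u||v|\cos\angle(u,v)$. As in any Euclidean cone, the geodesic $(w_s)_{s\in[0,1]}$ from $u$ to $v$ satisfies
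$$|w_s|^2=(1-s)^2|u|^2+2s(1-s)\langle u,v\rangle+s^2|v|^2. \tag{1}$$

If $C\subset X$ is closed and convex, then $TC$ is convex in $TX$. Also $T(X_1\times X_2)=TX_1\times TX_2$. We write $u=(u_1,u_2)$, so that $\langle u,v\rangle=\langle u_1,v_1\rangle+\langle u_2,v_2\rangle$.

A closed convex set is *boundary-minimal* if no proper closed convex subset has the same boundary. The *radius* of $Z\subset\partial X$ is $\inf_{\xi\in Z}\sup_{\eta\in Z}\angle(\xi,\eta)$. We use the following published facts.

**(F1)** A horoball centred at $\xi$ has boundary $\{\eta:\angle(\xi,\eta)\le\pi/2\}$ [CM, Lemma 3.5]. So for nonempty $P\subset\partial X$, the set
$$P^*=\{\eta\in\partial X:\angle(\xi,\eta)\le\pi/2\text{ for all }\xi\in P\}$$
is the boundary of a closed convex set, namely the intersection of the horoballs centred in $P$ through a base point.

**(F2)** Let $Z\neq\emptyset$ be the boundary of a closed convex set. If $Z$ is finite-dimensional and has radius at most $\pi/2$, then some point of $Z$ is fixed by all isometries of $Z$ [BL, Proposition 1.4].

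**(F3)** Let $Z$ be the boundary of a closed convex set, with radius greater than $\pi/2$. Then boundary-minimal sets with boundary $Z$ exist. Their union is closed and convex, and it splits as a product $B\times A$ in which these sets are the fibres $B\times\{a\}$ [CM, Proposition 3.6]. An isometry preserving $Z$ permutes the fibres, and therefore acts factorwise [BH, I.5.3].

**(F4)** Let $X$ be unbounded and admit a cocompact action. Then:

- $\partial X$ has finite dimension $n$ and contains an isometric copy of the unit $n$-sphere [Kl, Theorem C].
- There is $R$ such that, for all $x,y\in X$, some ray from $x$ passes within $R$ of $y$ [GO].
- If the action is minimal, then $X$ is boundary-minimal [CM, Proposition 1.5].

**(F5)** If an $n$-dimensional CAT(1) space contains a unit $n$-sphere $S$, then every point is at distance at least $\pi$ from some point of $S$ [BL, Lemma 3.1].

For the sphere $S\subset\partial X$ in (F4), we need a standard strengthening of (F5). For all $\xi\in\partial X$ and $\zeta\in S$, there is an antipode $\xi'\in S$ of $\xi$ with
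$$\angle(\xi,\zeta)+\angle(\zeta,\xi')=\pi. \tag{2}$$
This is trivial if $\angle(\xi,\zeta)\in\{0,\pi\}$. Otherwise, (F5) in the space of directions at $\zeta$ lets us prolong the segment $[\xi,\zeta]$ inside $S$ to a local geodesic of length $\pi$. In a CAT(1) space such a path is a geodesic.

### Extremal slopes

Let $X_1,X_2$ be proper CAT(0) spaces, and let $C\subset X_1\times X_2$ be closed, convex and unbounded.

**Lemma 1.** *Let $q(v,w)=a_1\langle v_1,w_1\rangle+a_2\langle v_2,w_2\rangle$ with $a_1,a_2\in\mathbb R$. Suppose that $q(w,w)\le0$ for all $w\in TC$, and that $u\in TC$ satisfies $q(u,u)=0$. Then $q(u,v)\le0$ for all $v\in TC$.*

*Proof.* The geodesic $w_s$ from $u$ to $v$ lies in $TC$. Applying (1) in each factor gives
$$0\ge q(w_s,w_s)=2s(1-s)q(u,v)+s^2q(v,v).$$
Divide by $s$ and let $s\to0$. ∎

The function $\sigma(\xi)=|\xi_1|^2$ is continuous on $\partial C$, which is compact in the cone topology. Let $\sigma_+$ and $\sigma_-$ be its maximum and minimum, attained on the sets $P$ and $Q$ respectively. Lemma 1 gives, for all $v\in TC$,
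$$\langle\xi_1,v_1\rangle\le\sigma_+\langle\xi,v\rangle\quad(\xi\in P),\qquad
\langle\eta_1,v_1\rangle\ge\sigma_-\langle\eta,v\rangle\quad(\eta\in Q). \tag{3}$$
Thus $\sigma_-\langle\xi,\eta\rangle\le\langle\xi_1,\eta_1\rangle\le\sigma_+\langle\xi,\eta\rangle$. If $\sigma$ is not constant, it follows that
$$\langle\xi,\eta\rangle\ge0\quad\text{and}\quad\langle\xi_1,\eta_1\rangle\ge0\qquad\text{for all }\xi\in P,\ \eta\in Q. \tag{4}$$

**Lemma 2.** *Suppose that $C$ is invariant under a diagonal action of $\Gamma$, and that $|u_1|=\lambda|u_2|$ for all $u\in TC$. Then $\ell_{X_1}=\lambda\ell_{X_2}$. If $\Gamma$ is cocompact on $C$, then*
$$e(x,y)=d(x_1,y_1)-\lambda\, d(x_2,y_2)$$
*is bounded on $C\times C$.*

*Proof.* Fix $x\in C$. As $y\to\infty$ in $C$, the segments $[x,y]$ subconverge to rays in $C$, and the speeds of their components converge. Hence $e(x,y)=o(d(x,y))$.

Every isometry of a CAT(0) space satisfies $\ell(\gamma)=\lim d(z,\gamma^nz)/n$. Indeed, considering midpoints of segments $[z,\gamma z]$ shows that $\ell(\gamma^2)=2\ell(\gamma)$, and the formula follows. Taking $y=\gamma^nx$ proves the first claim.

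The function $e(x,\cdot)$ vanishes along all rays in $C$ from $x$. In the cocompact case, (F4) therefore gives $|e|\le(1+\lambda)R$. ∎

## 3. Proof of Theorem A

Part (ii) of the next lemma is a theorem of Ricks [Ri, Theorem A], and the proof follows his.

**Lemma 3.** *Let $X$ be one of the $\Gamma$-spaces in Theorem A.*

*(i) If $W\subset X$ is closed and convex, and $\partial W$ is nonempty and $\Gamma$-invariant, then $W=X$.*

*(ii) If $P\subset\partial X$ is nonempty and $\Gamma$-invariant, then $P^*=\emptyset$.*

*Proof.* (i) There is no fixed point at infinity, so $\partial W$ has radius greater than $\pi/2$ by (F2). By (F3) and minimality, $X=B\times A$, where $B$ is boundary-minimal with boundary $\partial W$. By irreducibility, $A$ is a point. So $X$ is boundary-minimal and $\partial W=\partial X$, whence $W=X$.

(ii) Otherwise $P^*=\partial X$ by (F1) and (i). Then $\partial X$ has radius at most $\pi/2$, and (F2) gives a fixed point at infinity. ∎

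*Proof of Theorem A.* All nonempty fibres $\{x_2:(x_1,x_2)\in C\}$ have the same boundary $\{\xi\in\partial X_2:(0,\xi)\in TC\}$, which is $\Gamma$-invariant. If it were nonempty, Lemma 3(i) would give $C=C'\times X_2$, and minimality would give $C'=X_1$. This is excluded. So $u_1\ne0$ for every nonzero $u\in TC$, and by symmetry $u_2\neq0$.

An unbounded sequence in $C$ with bounded $i$-th coordinate would produce a nonzero $u\in TC$ with $u_i=0$. Hence both projections are proper. Their images are closed, convex and invariant, so both are onto. The $X_i$ are unbounded, since otherwise $\Gamma$ would fix a circumcentre. So $C$ is unbounded.

Suppose that $\sigma$ is not constant. The directions of the rays $\xi_1$, for $\xi\in P$, form a nonempty invariant set $P_1\subset\partial X_1$. By (4), the direction of $\eta_1$ lies in $P_1^*$ for any $\eta\in Q$. This contradicts Lemma 3(ii). So $\sigma$ is a constant in $(0,1)$, and Lemma 2 applies. ∎

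## 4. Proof of Theorem B

Let $\Gamma$ act on proper CAT(0) spaces $Y_1,Y_2$. Call $C\subset Y_1\times Y_2$ a *correspondence* if:

- $C$ is closed, convex, unbounded and invariant;
- $\Gamma$ acts minimally and cocompactly on $C$;
- both projections $p_i:C\to Y_i$ are proper and onto.

The actions need not be proper.

**Proposition 4.** *Let $C$ be a correspondence on which $\sigma$ is not constant. Then there are splittings $Y_i=B_i\times A_i$, on which $\Gamma$ acts factorwise, such that $C$ is the product of a correspondence in $B_1\times B_2$ and a correspondence in $A_1\times A_2$.*

The use of the maximal-slope set and of antipodes in a round sphere in Step 2 is borrowed from [BMS].

*Proof.* **Step 1: the projections at infinity.** By properness of $p_i$ and cocompactness, a bound on $d(x_i,y_i)$ for $x,y\in C$ gives a bound on $d(x,y)$. So $u\mapsto u_i$ is injective on $TC$.

If $W\subset C$ is closed and convex, then so is $p_i(W)$, and
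$$T(p_iW)=p_i(TW).$$
To lift a ray of $p_i(W)$, lift a sequence of its points tending to infinity and take a limit of segments in $W$. In particular, $p_i$ induces a bijection $\partial C\to\partial Y_i$.

If $\xi,\xi'\in\partial C$ are antipodes, then
$$-1=\langle\xi_1,\xi_1'\rangle+\langle\xi_2,\xi_2'\rangle\ge-|\xi_1||\xi_1'|-|\xi_2||\xi_2'|\ge-1 .$$
So $|\xi_i|=|\xi_i'|$, and the directions of $\xi_i$ and $\xi_i'$ are antipodes. In particular, $P$ contains all antipodes of its points.

**Step 2: splitting $C$.** Let $Z=P^*\subset\partial C$. It is invariant, and it contains $Q$ by (4). We claim that every $\eta\in Z$ has an antipode in $Z$.

Let $S\subset\partial C$ be the sphere from (F4), and let $\eta'\in S$ be an antipode of $\eta$. Given $\xi\in P$, choose an antipode $\xi'$ as in (2), with $\zeta=\eta'$. Then $\xi'\in P$, so
$$\angle(\xi,\eta')=\pi-\angle(\eta',\xi')\le\angle(\eta,\xi')\le\pi/2 .$$
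Thus $\eta'\in Z$, as claimed.

Consequently $Z$ has radius $\pi$, and every point of $P$ is at angle exactly $\pi/2$ from every point of $Z$. By (F1), (F3) and minimality, there is an invariant splitting $C=B\times A$ whose fibres $B\times\{a\}$ are boundary-minimal with boundary $Z$.

A ray in a product has zero component in a factor if it makes angle at least $\pi/2$ with every boundary point of that factor. Hence $P\subset\partial A$, and both factors are unbounded.

**Step 3: splitting $Y_i$.** Let $Z_i\subset\partial Y_i$ be the image of $Z$. By Step 1, it has radius $\pi$ and is the boundary of each closed convex set $p_i(B\times\{a\})$.

These sets are boundary-minimal. Indeed, if a closed convex subset has boundary $Z_i$, then its preimage in $B\times\{a\}$ has boundary $Z$ by Step 1, and so is all of $B\times\{a\}$.

These sets also cover $Y_i$. So (F3) gives an invariant splitting $Y_i=B_i\times A_i$, with $\partial B_i=Z_i$, in which
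$$p_i(b,a)=(h_i(b,a),g_i(a)).$$

**Step 4: $h_i$ does not depend on $a$.** Let $\xi\in P$. For all $\eta\in Z$, (3) gives $\langle\xi_1,\eta_1\rangle\le\sigma_+\langle\xi,\eta\rangle=0$. So the $B_1$-component of $\xi_1$ is zero, and in fact $\langle\xi_1,\eta_1\rangle=0$. Then
$$\langle\xi_2,\eta_2\rangle=\langle\xi,\eta\rangle-\langle\xi_1,\eta_1\rangle=0$$
for all $\eta\in Z$, so the $B_2$-component of $\xi_2$ is zero too.

Fix $i$ and $b$, and put $k=h_i(b,\cdot):A\to B_i$. This map is Lipschitz and sends constant-speed geodesics to constant-speed geodesics. So its graph is closed and convex, and it induces a map $TA\to TB_i$. We have just shown that $k\xi=0$ for $\xi\in P$.

Let $\zeta\in\partial A$ maximize $\mu=|k\zeta|^2$. Lemma 1, applied to the graph of $k$, gives
$$0=\langle k\zeta,k\xi\rangle\le \mu\langle\zeta,\xi\rangle\qquad(\xi\in P).$$
If $\mu>0$, then $\zeta\in P^*=\partial B$, which is impossible. So $k$ is constant along every ray. A nonempty fibre of $k$ is then a closed convex subset of $A$ with full boundary. The action on $A$ is minimal and cocompact, so $A$ is boundary-minimal by (F4). Hence $k$ is constant.

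It follows that
$$C=\{(h_1(b),h_2(b)):b\in B\}\times\{(g_1(a),g_2(a)):a\in A\}.$$
Both factors are unbounded, and they inherit the other properties of a correspondence from $C$. ∎

*Proof of Theorem B.* Start with a nonempty closed convex subset of $X_1\times X_2$ on which $\Gamma$ acts cocompactly. All its nonempty invariant subsets meet one fixed compact set. So, by Zorn's lemma, it contains a minimal nonempty invariant closed convex set $C$.

Since $\Gamma$ is cocompact on $C$ and properly discontinuous on $X_i$, the projection $p_i:C\to X_i$ is proper. Thus $Y_i=p_i(C)$ is closed and convex, and $\Gamma$ acts cocompactly on it. Taking preimages in $C$ shows that this action is minimal. Since $\Gamma$ is infinite, $C$ is unbounded. So $C\subset Y_1\times Y_2$ is a correspondence.

Apply Proposition 4 repeatedly. A product of $m$ unbounded proper CAT(0) spaces has Tits boundary of dimension at least $m-1$, so the process stops by (F4). We obtain $C=C^1\times\dots\times C^m$, where each $C^j\subset Y_1^j\times Y_2^j$ is a correspondence with constant $\sigma$. This constant lies in $(0,1)$ because the projections are proper. Lemma 2, applied to each $C^j$, finishes the proof. ∎

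## 5. Proof of Theorem D

### The temporal distance

We recall standard facts about a contact Anosov flow $\varphi^t$ with contact form $\alpha$ (see [KH, Li]). The bundles $E^u,E^s$ are Hölder continuous, with some exponent $\theta\in(0,1]$, and $E^u\oplus E^s=\ker\alpha$. The form $\omega=d\alpha$ vanishes on each of them and pairs them nondegenerately.

Let $W^u,W^s$ be the strong unstable and stable foliations, with leaf metrics $d^u,d^s$. After averaging a Riemannian metric over a long time interval, there are $0<a\le b$ such that
$$e^{at}d^u(x,y)\le d^u(\varphi^tx,\varphi^ty)\le e^{bt}d^u(x,y)\qquad(t\ge0), \tag{5}$$
and likewise for $d^s$ and $\varphi^{-t}$. We take the same $\theta,a,b$ for both flows. Below, $c$ and $K$ denote positive constants that depend only on the flows and $h$, and may change from line to line.

Local strong stable and unstable manifolds are characterized dynamically. Hence $h$ and $h^{-1}$ preserve both foliations and are uniformly continuous for the leaf metrics.

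The *coordinate* at $x$ of a nearby point $y\in W^u(x)$ is the $E^u_x$-component $u$ of $\exp_x^{-1}y$. This identifies a neighbourhood of $x$ in its leaf with a ball of uniform radius in $E^u_x$. On this ball,
$$\tfrac12|u|\le d^u(x,y)\le2|u|,\qquad \exp_x^{-1}y=u+O(|u|^{1+\theta}).$$
The coordinate $s\in E^s_x$ of a nearby point $z\in W^s(x)$ is defined in the same way.

A *triple* is $\tau=(x,y,z)$ with $y\in W^u(x)$ and $z\in W^s(x)$. Its *size* is $\max(d^u(x,y),d^s(x,z))$. If the size $r$ is small, the local product structure gives unique points $p\in W^s_{\rm loc}(y)$ and $q\in W^u_{\rm loc}(z)$, and a unique small number $\Delta(\tau)$, such that
$$q=\varphi^{\Delta(\tau)}p .$$
By uniform transversality, $d^s(y,p)$, $d^u(z,q)$ and $|\Delta(\tau)|$ are $O(r)$. The number $\Delta(\tau)$ is the *temporal distance*. Its invariance under conjugacy also underlies the earlier results [FO, H2, GRH1].

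The next estimate is known; see Katok–Burns [KB] and Liverani [Li, Appendix B]. We include a proof.

**Lemma 5.** *A triple of small size $r$, with coordinates $u,s$, satisfies*
$$|\Delta(\tau)-\omega_x(u,s)|\le Kr^{2+\theta}.$$

*Proof.* Form the loop $x\to y\to p\to q\to z\to x$ from paths of length $O(r)$. These lie, in order, in an unstable leaf, a stable leaf, an orbit, an unstable leaf and a stable leaf. The integral of $\alpha$ over the loop is $\Delta(\tau)$.

Work in the chart $\exp_x^{-1}$, and let $U,V$ denote the components in $E^u_x,E^s_x$. The constant form $\omega_x$ is the differential of $\omega_x(U,dV)$. It differs from $d\alpha$ by $O(r)$ on the cone over the loop, and this cone has area $O(r^2)$. By Stokes' theorem,
$$\Delta(\tau)=\oint\omega_x(U,dV)+O(r^3).$$

By Hölder continuity of the splitting, $V$ has total variation $O(r^{1+\theta})$ on the unstable sides and on the orbit side. Likewise, $U$ has total variation $O(r^{1+\theta})$ on the stable sides. In particular $U=O(r^{1+\theta})$ on the side $z\to x$. So all sides except $y\to p$ contribute $O(r^{2+\theta})$.

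On the side $y\to p$ we have $U=u+O(r^{1+\theta})$, and $V$ changes by $s+O(r^{1+\theta})$. This side contributes $\omega_x(u,s)+O(r^{2+\theta})$. ∎

By uniqueness, $\Delta(\varphi^t\tau)$ is constant on any time interval during which the size stays small. By (5), the size is largest at an endpoint of the interval. By uniform continuity, $h$ preserves the temporal distance of small triples. Hence there is $\varepsilon_0>0$ such that, for every triple $\tau$ in $N_1$ and every $T\in\mathbb R$,
$$\varphi_1^T\tau\text{ and }h\tau\text{ have size at most }\varepsilon_0\quad\Longrightarrow\quad\Delta_1(\varphi_1^T\tau)=\Delta_2(h\tau). \tag{6}$$

### The conjugacy is almost Lipschitz

A *pair* $\Pi$ consists of two distinct points of $N_1$ on one strong unstable leaf or on one strong stable leaf. Let $|\Pi|_1(t)$ be the leaf distance between the points of $\varphi_1^t\Pi$. Let $|\Pi|_2(t)$ be the leaf distance between the points of $\varphi_2^th\Pi$.

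By (5), for each $r>0$ there is a unique time $T_i(\Pi,r)$ at which $|\Pi|_i=r$. Define the maximal *delay* at scale $r$ by
$$D(r)=\sup_\Pi\,|T_1(\Pi,r)-T_2(\Pi,r)|,$$
where the supremum is over both stable and unstable pairs.

For small $r$, uniform continuity of $h^{\pm1}$ shows that $|\Pi|_2$ lies in a fixed compact subset of $(0,\infty)$ whenever $|\Pi|_1=r$. So $D(r)<\infty$ by (5). Moreover $|T_i(\Pi,r)-T_i(\Pi,r')|\le a^{-1}|\log(r/r')|$. Thus $D$ is locally bounded on $(0,\infty)$.

The key point is that a nearly maximal delay persists at a much larger scale.

**Lemma 6.** *For all sufficiently small $r$, we have $D(r)\le D(r^{1-\theta/4})+K$.*

*Proof.* Put $\rho=r^{1-\theta/4}$. Since $(1-\theta/4)(1+\theta)>1$,
$$\rho^{2+\theta}=o(\rho r)\qquad(r\to0). \tag{7}$$

Choose a pair $\Pi=(x,y)$ whose delay at scale $r$ is at least $D(r)-1$. The setting is symmetric under reversing time and under exchanging the two flows. We may also move $\Pi$ along the flow. So we may assume that $\Pi$ is unstable and that
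$$T_2(\Pi,r)=0,\qquad T:=T_1(\Pi,r)\ge D(r)-1 .$$

**A dual stable pair.** The coordinate $u_2$ of $hy$ at $hx$ has norm comparable to $r$. By nondegeneracy of $\omega_2$, there is a stable pair $\Sigma=(x,z)$ with $|\Sigma|_2(0)=r$ such that the coordinate $s_2$ of $hz$ satisfies $\omega_2(u_2,s_2)\ge cr^2$. For $\tau=(x,y,z)$, Lemma 5 gives
$$\Delta_2(h\tau)\ge cr^2 .$$

The delay of $\Sigma$ at scale $r$ is at most $D(r)\le T+1$. So $|\Sigma|_1(T+1)\le r$, and hence $|\Sigma|_1(T)\le e^br$. Therefore $\varphi_1^T\tau$ has size at most $Kr$. Let $u,s$ be its coordinates; $|u|$ is comparable to $r$. By (6) and Lemma 5,
$$\omega_1(u,s)\ge cr^2 .$$

**Enlarging the unstable pair.** Choose an unstable pair $\Pi'=(x,y')$ such that $|\Pi'|_1(T)=\rho$ and the coordinate of $\varphi_1^Ty'$ is a positive multiple of $u$. The multiplier is comparable to $\rho/r$. Put $\tau'=(x,y',z)$. By Lemma 5 and (7),
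$$\Delta_1(\varphi_1^T\tau')\ge c\rho r .$$

Let $m=|\Pi'|_2(0)$. We claim that $m\ge c\rho$. This is clear if $m>\rho$. Otherwise $h\tau'$ has size at most $\rho$, so (6) and Lemma 5 give
$$c\rho r\le\Delta_2(h\tau')\le Kmr+K\rho^{2+\theta}.$$
The claim now follows from (7).

By (5), the claim implies $T_2(\Pi',\rho)\le K$. Since $T_1(\Pi',\rho)=T$, we obtain $D(\rho)\ge T-K\ge D(r)-1-K$. ∎

After $O(\log\log(1/r))$ iterations of $r\mapsto r^{1-\theta/4}$, the scale lies in a fixed compact subset of $(0,\infty)$. So Lemma 6 gives $D(r)\le K\log\log(1/r)$ for small $r$. If $|\Pi|_1(0)=r$, then by (5)
$$|\Pi|_2(0)\le re^{bD(r)}\le r\,(\log(1/r))^K. \tag{8}$$
The same holds with the indices exchanged.

### The conjugacy is $C^1$

Let $F_x$ and $G_x$ express $h$ on the local unstable and stable leaves of $x$, in the coordinates at $x$ and $hx$. Put $\beta=\theta/2$, and define $\varepsilon>0$ by $(1-\varepsilon)(2+\theta)=2+\beta$. By (8),
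$$|F_x(u)|\le K|u|^{1-\varepsilon},\qquad |G_x^{-1}(s)|\le K|s|^{1-\varepsilon}.$$

Let $r$ be small, let $|u|\le r$, and let $e\in E^s_{hx}$ be a unit vector. The triple at $x$ with coordinates $u$ and $G_x^{-1}(re)$ has size $O(r^{1-\varepsilon})$, and so does its image under $h$. By (6) and Lemma 5,
$$\omega_2(F_x(u),e)=\omega_1\bigl(u,\,r^{-1}G_x^{-1}(re)\bigr)+O(r^{1+\beta}).$$
The main term on the right is linear in $u$. Let $e$ run through an orthonormal basis. By nondegeneracy of $\omega_2$, there is a linear map $L_{x,r}:E^u_x\to E^u_{hx}$ with
$$|F_x(u)-L_{x,r}u|\le Kr^{1+\beta}\qquad(|u|\le r).$$

It follows that $\|L_{x,r}-L_{x,r/2}\|\le Kr^\beta$. So these maps converge along dyadic scales to a linear map $L^u_x$ satisfying
$$|F_x(u)-L^u_xu|\le K|u|^{1+\beta}.$$
On unit vectors, $L^u_xu$ is the uniform limit of $r^{-1}F_x(ru)$, so it is continuous in $x$. Reversing time gives a continuous family $L^s_x$ with the same estimate on stable leaves.

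Let $L_x:T_xN_1\to T_{hx}N_2$ equal $L^u_x$ on $E^u_x$ and $L^s_x$ on $E^s_x$, and let it send the flow generator to the flow generator. It is continuous in $x$.

A nearby point $\exp_xv$ is reached from $x$ by an unstable move, a stable move and a move along the flow, each of length $O(|v|)$. In a chart, the three displacements equal the three components of $v$ up to $o(|v|)$. By the estimates above and continuity, the displacements of their images equal $L_x$ applied to those components, up to $o(|v|)$. Hence $dh_x=L_x$, and $h$ is $C^1$. The same argument applies to $h^{-1}$. This proves Theorem D. ∎

A $C^1$ conjugacy preserves $E^u$, $E^s$ and the flow generator. Therefore
$$h^*\alpha_2=\alpha_1. \tag{9}$$

## 6. From a $C^1$ conjugacy to a compact convex core

**Proposition 7.** *In the setting of Theorem C, let $\Psi:SX_1\to SX_2$ be an equivariant $C^1$ diffeomorphism conjugating the geodesic flows. Then there is a $\Gamma$-invariant continuous convex function on $X_1\times X_2$ whose sublevel sets are compact modulo $\Gamma$.*

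*Proof.* Both manifolds have the same dimension $n\geq 2$. Write $\pi$ for the footpoint projections. Each geodesic flow is the Reeb flow of the form $\alpha_v(\zeta)=\langle d\pi\,\zeta,v\rangle$, and it is Anosov on the compact quotient.

For $v\in SX_1$, let $c_1,c_2$ be the geodesics with initial vectors $v,\Psi v$. For $\zeta\in T_vSX_1$, let
$$J_1(t)=d\pi\,d\varphi_1^t\,\zeta,\qquad J_2(t)=d\pi\,d\varphi_2^t\,d\Psi\,\zeta .$$
These are Jacobi fields along $c_1,c_2$ with $J_i'\perp c_i'$. By (9), the constants $\langle J_1,c_1'\rangle$ and $\langle J_2,c_2'\rangle$ both equal $\alpha_1(\zeta)$. Put $Q_i=\langle J_i,J_i'\rangle$. These functions do not change if we add a multiple of the flow generator to $\zeta$.

**Step 1: there is $L>0$ such that, for all $v$ and all nonzero $\zeta\in\ker\alpha_1$,**
$$Q_2(s)>Q_1(0)\qquad\text{for all }s>L. \tag{10}$$

Let $E_i=|J_i|^2+|J_i'|^2$. These are the squared Sasaki norms of $d\varphi_1^t\zeta$ and of its image under $d\Psi$. By cocompactness, $K^{-1}E_1\le E_2\le KE_1$. The curvature is bounded above by a negative constant, so
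$$Q_i'=|J_i'|^2-\langle R(J_i,c_i')c_i',J_i\rangle\ge cE_i>0 .$$
Also $|Q_i|\le E_i/2$. So there is a uniform $L$ such that $g=Q_1-Q_2$ satisfies $|g|\le LQ_1'$ and $|g|\le LQ_2'$.

Suppose that $s>0$ and $Q_2(s)\le Q_1(0)$. Put $I=\int_0^s|g|$. For $t\in[0,s]$,
$$g(t)\ge\int_0^tQ_1'+\int_t^sQ_2'\ge I/L .$$
The middle expression is positive, so $I>0$. Integrating over $[0,s]$ gives $I\ge sI/L$. Hence $s\le L$, which proves (10).

**Step 2: local convex functions.** Define an equivariant proper $C^1$ map
$$\Theta:SX_1\times[L,\infty)\to X_1\times X_2,\qquad\Theta(v,s)=(\pi v,\ \pi\varphi_2^s\Psi v).$$
Its differential is
$$d\Theta(\zeta,\delta)=\bigl(J_1(0),\ J_2(s)+\delta\,c_2'(s)\bigr). \tag{11}$$

Suppose this vanishes and $s>L$. Then $J_1(0)=0$, so $\alpha_1(\zeta)=0$ and $J_2\perp c_2'$. Hence $\delta=0$ and $J_2(s)=0$. Thus $Q_1(0)=Q_2(s)=0$, and (10) forces $\zeta=0$. Source and target have dimension $2n$, so $\Theta$ is a local diffeomorphism on $\{s>L\}$.

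Let $y\mapsto(v(y),s(y))$ be a local inverse, and put $w(y)=\varphi_2^{s(y)}\Psi v(y)$. For the vector $e=(e_1,e_2)$ in (11),
$$ds(e)=\delta=\langle e_2,w\rangle-\langle e_1,v\rangle .$$
So $\nabla s=(-v,w)$. This field is $C^1$, so $s$ is $C^2$. The covariant derivative of $\nabla s$ in the direction $e$ is $(-J_1'(0),J_2'(s))$. By (10),
$$\operatorname{Hess}s\,(e,e)=Q_2(s)-Q_1(0)\ge0 .$$
Thus every such local function $s$ is convex.

**Step 3: a global convex function.** Define
$$f(x)=\max\bigl(\{L\}\cup\{s:\ x=\Theta(v,s)\text{ for some }v\}\bigr).$$
This function is $\Gamma$-invariant. Since $\Theta$ is proper, the maximum is attained and $f$ is upper semicontinuous.

Near each point $x$ there is a continuous convex function that is at most $f$ and equals $f$ at $x$. If $f(x)=L$, take the constant $L$. Otherwise take the function $s$ of Step 2, for a local inverse through a maximizing pair $(v,s)$. In particular, $f$ is continuous.

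This local support property implies convexity. Otherwise, on some geodesic segment, $f$ minus its affine interpolation has a positive maximum. Consider the last point where this maximum is attained. There the supporting function minus the same affine function is convex and has a local maximum, so it is locally constant. The maximum is then also attained at later points, a contradiction.

**Step 4: the sublevel sets are cocompact.** By cocompactness, the sets $\pi\Psi(S_{x_1}X_1)$ have diameter at most some $K$ independent of $x_1$. Fix $x_1$ and a point $o\in\pi\Psi(S_{x_1}X_1)$. If $(x_1,x_2)=\Theta(v,s)$, then
$$|d(o,x_2)-s|\le K. \tag{12}$$

Let $\Omega=\{x_2:d(o,x_2)>L+K\}$, which is connected because $n\ge2$. Consider the set of $x_2\in\Omega$ such that $(x_1,x_2)$ lies in the image of $\Theta$. It is nonempty by (12). It is closed in $\Omega$ by properness. It is open by Step 2, since (12) forces $s>L$. So it is all of $\Omega$.

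By (12), $f(x_1,x_2)\ge d(o,x_2)-K$ on $\Omega$. Off $\Omega$ this inequality holds because $f\ge L$. Hence each sublevel set of $f$ is compact over every compact subset of $X_1$. Since $\Gamma$ is cocompact on $X_1$, the proposition follows. ∎

*Proof of Theorem C.*

(1)⇒(2). The action on $X_1$ is proper and $X_2$ is unbounded. So $\Gamma$ is not cocompact on the whole product.

(2)⇒(3). Each $X_i$ is irreducible and has discrete Tits boundary. The action on it is minimal and has no fixed point at infinity. Apply Theorem A.

(3)⇒(4). Rescale so that the spectra are equal. It is classical that the geodesic flows are then conjugate by a $\Gamma$-equivariant homeomorphism: one corrects the equivariant orbit equivalence using the Livšic theorem ([H1]; see also [KH, Theorem 19.2.9]). Theorem D, applied on the compact quotients, shows that this homeomorphism is a $C^1$ diffeomorphism.

(4)⇒(1). Take a nonempty sublevel set of the function in Proposition 7. Rescaling a factor does not change which subsets of the product are convex. ∎

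*Proof of Corollary E.* (a) The geodesic flows are conjugate by a $C^1$ diffeomorphism $h$, and $h^*\alpha_2=\alpha_1$ by (9). Stokes' theorem on $C^1$ discs gives $h^*d\alpha_2=d\alpha_1$. So $h$ preserves the volume form $\alpha\wedge(d\alpha)^{n-1}$. The total mass of this form is a dimensional constant times the volume of the manifold.

(b) By Theorem C, the hypothesis of the Dey–Liu conjecture holds exactly when the marked length spectra agree after rescaling. For that scaling, both conjectures assert that there is an equivariant isometry. ∎

## References

[BCG] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BK] K. Burns, A. Katok, *Manifolds with non-positive curvature*, Ergodic Theory Dynam. Systems 5 (1985).

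[BL] A. Balser, A. Lytchak, *Centers of convex subsets of buildings*, Ann. Global Anal. Geom. 28 (2005).

[BMS] H. Bennett, C. Mooney, R. Spatzier, *Affine maps between CAT(0) spaces*, Geom. Dedicata 180 (2016).

[CM] P.-E. Caprace, N. Monod, *Isometry groups of non-positively curved spaces: structure theory*, J. Topol. 2 (2009).

[Cr] C. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990).

[DL] S. Dey, B. Liu, *Rigidity of convex co-compact diagonal actions*, arXiv:2408.03462.

[FO] J. Feldman, D. Ornstein, *Semi-rigidity of horocycle flows over compact surfaces of variable negative curvature*, Ergodic Theory Dynam. Systems 7 (1987).

[GL] C. Guillarmou, T. Lefeuvre, *The marked length spectrum of Anosov manifolds*, Ann. of Math. 190 (2019).

[GO] R. Geoghegan, P. Ontaneda, *Boundaries of cocompact proper CAT(0) spaces*, Topology 46 (2007).

[GRH1] A. Gogolev, F. Rodriguez Hertz, *Smooth rigidity for higher dimensional contact Anosov flows*, arXiv:2206.06449.

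[GRH2] A. Gogolev, F. Rodriguez Hertz, *Symplecto-rigidity and bootstrap for Anosov symplectomorphisms and contact Anosov flows*, arXiv:2609.10769.

[H1] U. Hamenstädt, *Time-preserving conjugacies of geodesic flows*, Ergodic Theory Dynam. Systems 12 (1992).

[H2] U. Hamenstädt, *Cocycles, symplectic structures and intersection*, Geom. Funct. Anal. 9 (1999).

[Hu] T. Humbert, *Local unmarked length spectrum rigidity for hyperbolic surfaces*, arXiv:2609.29188.

[KB] A. Katok, with K. Burns, *Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems*, Ergodic Theory Dynam. Systems 14 (1994).

[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

[Kl] B. Kleiner, *The local structure of length spaces with curvature bounded above*, Math. Z. 231 (1999).

[KL] B. Kleiner, B. Leeb, *Rigidity of invariant convex sets in symmetric spaces*, Invent. Math. 163 (2006).

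[Li] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).

[Ot] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).

[Qu] J.-F. Quint, *Groupes convexes cocompacts en rang supérieur*, Geom. Dedicata 113 (2005).

[Ri] R. Ricks, *Detecting product splittings of CAT(0) spaces*, arXiv:1804.06374.
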